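\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{observation}{Observation}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Planar polynomial differential systems with invariant algebraic curves:
an effective bound for the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
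\maketitle

\begin{abstract}
In this article we study Poincar\'e's problem of bounding the degree of the
invariant algebraic curves of a given planar polynomial system. Dicritical
singularities are allowed, and neither a first integral nor a bound on the genus
is assumed. We prove that, after reduction of singularities, the class of an
invariant curve is determined by its local separatrices up to multiples of at
most one class $T$, with $T^2=0$. For systems with algebraic coefficients we then
construct an algorithm which bounds the degrees of all irreducible invariant
curves. It stops unless $T$ exists, has no effective multiple, and is represented
by a diffuse invariant current in every complex embedding of the coefficients.
We know of no such system, but we do not prove that there is none. In particular
the problem is solved for foliations without a diffuse invariant current, and
for foliations of degree $d$ with at least $d^2$ non-dicritical singular points.
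\end{abstract}

\section{Introduction}

Let $p,q\in\C[x,y]$ be coprime. We study the differential system
\begin{equation}\label{sys}
\frac{dx}{dt}=p(x,y),\qquad \frac{dy}{dt}=q(x,y)
\end{equation}
and the foliation $\F$ which it induces on the complex projective plane. We write
$d$ for the degree of $\F$. It equals $\max(\deg p,\deg q)$ when the line at
infinity is invariant.

\begin{definition}
The curve $f=0$, where $f\in\C[x,y]$ is not constant, is invariant for
\eqref{sys} if $pf_x+qf_y=kf$ for some polynomial $k$, its cofactor.
\end{definition}

Darboux's method of integration \cite{Darb} starts from such curves. Those of a
prescribed degree are found by elimination, and in low degree they can be
classified, as Schlomiuk and Vulpe \cite{SV} did for quadratic systems with
invariant lines of total multiplicity four. To find all of them one needs a bound
for their degree. The search for this bound goes back to Poincar\'e \cite{Poi}.

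The degree is at most $d+2$ for nodal curves \cite{CL} and for curves which avoid
the dicritical singularities \cite{Car}; see also \cite{CC}. In general no bound
in terms of $d$ exists, even for quadratic systems without a rational first
integral \cite{MO,ChL}. Lins Neto \cite{LN} showed that fixing the analytic types
of the singularities does not help. A bound must therefore be computed from the
system itself.

For the curves of a rational first integral this has been done. Galindo and
Monserrat \cite{GM} treated foliations with one dicritical divisor, and Huang, Liu
and Zhang \cite{HLZ} recently gave an algorithm in general. The latter proof works
with the fibration defined by the first integral and, as its authors point out,
says nothing about the invariant curves of a system which has none. These are the
curves which concern us here.

We address the following two problems:

\smallskip
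I) Describe, by finitely many computable data, the divisor classes which can
contain an irreducible invariant curve.

\smallskip
II) Compute from the coefficients of a system a bound for the degrees of all its
irreducible invariant curves.

\smallskip
Problem I is solved for all systems in Theorem \ref{th:lines}: the classes lie in
finitely many points or on finitely many parallel lines. Our main result is
Theorem \ref{th:main}. It solves Problem II for all systems with algebraic
coefficients except those of Definition \ref{df:exc}, of which we know no example.
We fall short of a complete solution by exactly this case. For every other system
one can decide whether an invariant algebraic curve exists and, if there is no
rational first integral, list all the irreducible ones. This applies, for instance,
to every quadratic system with $d=2$ which has four non-dicritical singular points
in $\PP_2(\C)$.

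Several of our tools are known. The values of a cofactor at singular points were
used in \cite{CGG}, and local data are used to search for invariant curves in
\cite{CS,Cof}. Classes of square zero occur in \cite{GM} as candidates for the
fibre of a first integral. Lemma \ref{lm:iso} is a form of Bott's vanishing theorem
\cite{BB}, and Lemma \ref{lm:dual} adapts Sullivan's duality for foliation cycles
\cite{Sul}. The passage from a torsion normal bundle to a pencil in
\S\ref{ss:eff} is classical; see \cite{Nee,Tot}.

\section{Divisors associated to invariant curves}

We recall some facts from \cite{Bru}. By Seidenberg's theorem, finitely many
blow-ups at singular points give a morphism $\pi:S\to\PP_2$ such that the
transformed foliation $\G$ has only \emph{reduced} singularities. This means that
the eigenvalues can be ordered so that $\lambda_1\ne0$ and
$\lambda_2/\lambda_1\notin\Q_{>0}$. A reduced singularity has exactly two formal
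separatrices, and they are smooth and transverse. A singular point of $\F$ is
\emph{dicritical} if some exceptional curve over it is not invariant.

\begin{notation}
We denote by $H$ the pull-back to $S$ of the class of a line, by $E_i$ the
irreducible exceptional curves, and by $s$ the number of singular points of $\G$.
A plane curve is identified with its strict transform $C$, so that its degree is
$H\cdot C$.
\end{notation}

The classes $H,E_i$ form a basis of $\Pic(S)$. If $\rho$ is their number, the
intersection form has signature $(1,\rho-1)$, and it is negative definite on the
span of the $E_i$. We shall often use the following consequence (the Hodge index
theorem):
\begin{equation}\label{hodge}
\text{if } T\ne0,\ T^2=0,\ Z\cdot T=0\ \text{ and }\ Z^2\ge0,\ \text{ then }Z\in\R T.
\end{equation}

\begin{notation}
For $z\in S$ we fix a vector field $v_z$ with isolated zeros which defines $\G$
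near $z$. Its components generate an ideal $I_z\subset\OO_z$, whose elements are
the values on $v_z$ of regular $1$-forms. We denote by $K_\G$ the line bundle of
$1$-forms along the leaves, and by $N^*\subset\Omega^1_S$ the rank one sheaf of
$1$-forms which vanish on the leaves. We put
$$\mathcal V=\bigoplus_{z\in\Sing\G}\OO_z/I_z .$$
\end{notation}

\begin{definition}\label{df:cof}
Let $\Delta=\sum a_j\Delta_j$ be a divisor with rational coefficients on $S$. A
rational section $\kappa$ of $K_\G$ is a cofactor of $\Delta$ if for every $z\in S$
the germ
\begin{equation}\label{res}
\sum_j a_j\frac{v_z(g_j)}{g_j}-\kappa(v_z)
\end{equation}
is regular, where $g_j$ is a local equation of $\Delta_j$. The classes of these
germs modulo $I_z$ form an element of $\mathcal V$, the residue of
$(\Delta,\kappa)$.
\end{definition}

Multiplying $g_j$ by a unit changes \eqref{res} by an element of $I_z$, so the
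residue is well defined. If $u$ is a rational function and $a\in\Q$, then
\begin{equation}\label{gauge}
\big(\Delta+a\dv u,\ \ \kappa+a\,du/u\big)
\end{equation}
has the same residue as $(\Delta,\kappa)$. Hence the following sets do not depend
on a choice of representatives.

\begin{notation}
For $r\in\mathcal V$ let $A(r)\subset\Pic(S)\otimes\Q$ be the set of classes which
admit a cofactor with residue $r$. We put $W=A(0)$.
\end{notation}

Since \eqref{res} is linear in $(\Delta,\kappa)$, the set $W$ is a $\Q$-vector
space, and each $A(r)$ is empty or a coset of $W$.

\begin{lemma}\label{lm:res}
There is a set $\mathcal R\subset\mathcal V$ of at most $4^s$ elements such that
the class of every irreducible invariant curve of $\G$ lies in $A(r)$ for some
$r\in\mathcal R$.
\end{lemma}

\begin{proof}
An invariant curve $C$ has the cofactor $\kappa=0$. At a singular point $z$, let
$g_1,g_2$ be equations of the two formal separatrices, with $v_z(g_i)=k_ig_i$. Up
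to a unit, the formal equation of $C$ at $z$ is $1$, $g_1$, $g_2$ or $g_1g_2$.
The ring $\OO_z/I_z$ is unchanged by completion. So the residue at $z$ is the class
of $0$, $k_1$, $k_2$ or $k_1+k_2$.
\end{proof}

When the coefficients of \eqref{sys} are algebraic numbers, we use the standard
algorithms over $\Qb$ for blow-ups, irreducible components and the cohomology of
coherent sheaves. In particular $S$ and $\G$ are computable. The irreducible
invariant curves of a given class form a constructible set defined over $\Qb$.
To bound their degrees it is therefore enough to consider curves over $\Qb$.

\begin{lemma}\label{lm:comp}
If the coefficients of \eqref{sys} are algebraic, then $\mathcal R$, $W$ and the
sets $A(r)$, $r\in\mathcal R$, are computable.
\end{lemma}

\begin{proof}
In coordinates along the eigendirections, the Taylor coefficients of the two
separatrices are found recursively by dividing by $j\lambda_1-\lambda_2$ and
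$j\lambda_2-\lambda_1$, $j\ge2$. These numbers are not zero. Let $\mathfrak m$ be
the maximal ideal at $z$. Since $g_i$ has order one, its class modulo
$\mathfrak m^{j+1}$ determines $k_i$ modulo $\mathfrak m^j$, and
$\mathfrak m^j\subset I_z$ for $j=\dim\OO_z/I_z$. This gives $\mathcal R$.

Let $L$ be the pull-back of a general line. Every class has a unique representative
$\Delta=a_0L+\sum a_iE_i$. A cofactor of $\Delta$ lies in the finite-dimensional
space $H^0(S,K_\G+L+\sum E_i)$. On a finite affine cover, the conditions of
Definition \ref{df:cof} with residue $r$ form a finite system of linear equations
in $(a,\kappa)$ over a number field. We eliminate $\kappa$, and find the rational
solutions $a$ by expanding the remaining equations in a $\Q$-basis of that field.
\end{proof}

\section{The null class and the currents associated to a system}

\begin{lemma}\label{lm:iso}
If $w,w'\in W$ and $C$ is an invariant curve of $\G$, then $w\cdot w'=0$ and
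$w\cdot C=0$. Consequently $\dim W\le1$.
\end{lemma}

\begin{proof}
After taking a multiple, represent $w$ by an integral divisor $\Delta$, with a
cofactor $\kappa$ of residue zero. Cover $S$ by affine open sets $U_i$ on which
$\Delta=\dv g_i$ and $\G$ is defined by a vector field $v_i$ with isolated zeros.
The function $v_i(g_i)/g_i-\kappa(v_i)$ belongs to the ideal of the components of
$v_i$. Hence it equals $\beta_i(v_i)$ for a regular $1$-form $\beta_i$ on $U_i$.

The rational forms $dg_i/g_i-\beta_i$ all restrict to $\kappa$ along the leaves.
Their differences
$$e_{ij}=d\log(g_i/g_j)-\beta_i+\beta_j$$
are therefore regular sections of $N^*$. The cocycle $(e_{ij})$ is cohomologous to
$(d\log(g_i/g_j))$, so it represents $c_1(w)$ in $H^1(S,\Omega_S^1)$.

Let $(e'_{ij})$ be the analogous cocycle for $w'$, on a common cover. The number
$w\cdot w'$ is computed by the class of $(e_{ij}\wedge e'_{jk})$ in
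$H^2(S,\Omega_S^2)$. This cocycle vanishes because $N^*$ has rank one. The number
$w\cdot C$ is computed by the pull-back of $(e_{ij})$ to the normalization of $C$.
This vanishes because $C$ is invariant. Finally, $\dim W\le1$ by \eqref{hodge}.
\end{proof}

A non-zero class of square zero is not orthogonal to $H$. So we can make the
following definition.

\begin{definition}
If $W\ne0$, the null class of the system is the primitive integral class $T\in W$
with $T\cdot H>0$. If $W=0$, we say that the system has no null class.
\end{definition}

The class $T$ lies in the closure of the positive cone, so $T\cdot M>0$ for every
ample class $M$.

\begin{theorem}\label{th:lines}
Let \eqref{sys} be any system over $\C$.

(i) If it has no null class, then the classes of the irreducible invariant curves
of $\G$ belong to a set of at most $4^s$ elements.

(ii) If it has a null class $T$, then these classes are orthogonal to $T$ and lie
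on at most $4^s$ lines $c+\Q T$.

(iii) If moreover no positive multiple of $T$ is effective, then each line contains
at most one irreducible invariant curve, and this curve has negative
self-intersection.

For a system with algebraic coefficients, $T$ and the points or lines in (i) and
(ii) are computable.
\end{theorem}

\begin{proof}
Statements (i), (ii) and the last assertion follow from Lemmas \ref{lm:res},
\ref{lm:comp} and \ref{lm:iso}. In (iii), an invariant curve $C$ with $C^2\ge0$
would be a positive multiple of $T$ by \eqref{hodge}. So $C^2<0$. A second curve
$C'$ on the same line would give $C\cdot C'=C^2<0$, which is impossible.
\end{proof}

It remains to bound the position of a curve on its line. For the rest of this
section the coefficients are algebraic and $T$ exists. We fix a number field $k_0$
over which the system, the blow-ups and the $E_i$ are defined. An embedding
$\sigma:k_0\to\C$ gives a complex surface $S_\sigma$ with a foliation $\G_\sigma$.
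Extending $\sigma$ to $\Qb$ carries invariant curves to invariant curves and
preserves their classes. Since $S$ is rational,
$H^2(S_\sigma,\R)=\Pic(S)\otimes\R$.

\begin{definition}
An invariant current of $\G_\sigma$ is a non-zero closed positive $(1,1)$-current
$\Theta$ on $S_\sigma$ such that $\Theta\wedge\theta=0$ for every local section
$\theta$ of $N^*$. It is diffuse if it has no mass on any algebraic curve.
\end{definition}

Away from the singular points, a diffuse invariant current is given by a transverse
invariant measure.

\begin{notation}
Let $M_1,\dots,M_\rho$ be very ample classes which form a basis of
$\Pic(S)\otimes\Q$, with $M_1-H$ nef. Let $\eta_j$ be the pull-back to $S_\sigma$
of the form $\frac i2\partial\bar\partial\log\|\cdot\|^2$ by an embedding
associated to $M_j$ and defined over $k_0$. Writing $J$ for the complex structure,
we denote by $\mathcal K_\sigma$ the compact set of real tangent vectors $\xi$ of
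$S_\sigma$ such that $\eta_1(\xi,J\xi)=1$ and $\theta(\xi)=0$ for all local
sections $\theta$ of $N^*$.
\end{notation}

The class of $\eta_j$ is a positive multiple of $M_j$, with a factor independent
of $j$. We embed $S_\sigma$ in some $\R^N$ by sending a point of projective space
to the orthogonal projector onto it. Then $S_\sigma$, $J$, $\eta_j$ and
$\mathcal K_\sigma$ are semi-algebraic over the real algebraic numbers.

\begin{definition}
A certificate consists of an embedding $\sigma$, a class $\Lambda=\sum a_jM_j$ with
$a_j\in\Q$ and $\Lambda\cdot T=0$, and a polynomial $1$-form $\beta$ on $\R^N$ with
rational coefficients, such that $\alpha=\sum a_j\eta_j+d\beta$ satisfies
\begin{equation}\label{cert}
\alpha(\xi,J\xi)\ge1\qquad\text{for all }\xi\in\mathcal K_\sigma .
\end{equation}
\end{definition}

The candidates for a certificate can be enumerated, and \eqref{cert} is decidable
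by Tarski's theorem \cite{BPR}.

\begin{lemma}\label{lm:dual}
If there is no certificate with the embedding $\sigma$, then $\G_\sigma$ has an
invariant current of class $T$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the space of closed smooth real $2$-forms $\alpha$ on
$S_\sigma$ with $[\alpha]\cdot T=0$. Suppose that $\alpha(\xi,J\xi)>0$ on
$\mathcal K_\sigma$ for some $\alpha\in\mathcal A$. By compactness we may rescale
so that $\alpha(\xi,J\xi)\ge2$. Write $\alpha=\sum a_j\eta_j+d\beta$ with $a_j$
real and $\beta$ smooth. The hyperplane $T^\perp$ is rational, so we can
approximate $(a_j)$ by a rational point of it. By Weierstrass' theorem we can
approximate $\beta$ in the $C^1$ norm by a polynomial form with rational
coefficients. This gives a certificate, contrary to our assumption.

Hence the functions $\xi\mapsto\alpha(\xi,J\xi)$, $\alpha\in\mathcal A$, form a
subspace of $C(\mathcal K_\sigma)$ which misses the open cone of positive
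functions. By the theorems of Hahn--Banach and Riesz, some probability measure
$\mu$ on $\mathcal K_\sigma$ annihilates this subspace. Put
$$\Theta(\alpha)=\int_{\mathcal K_\sigma}\alpha(\xi,J\xi)\,d\mu(\xi).$$
This is a positive $(1,1)$-current with $\Theta(\eta_1)=1$. We have
$\Theta\wedge\theta=0$ because $\theta(\xi)=\theta(J\xi)=0$ on
$\mathcal K_\sigma$. The current is closed because $\mathcal A$ contains the exact
forms. Its class is orthogonal to $T^\perp$, hence is a multiple of $T$. The
multiple is positive because $\Theta(\eta_1)>0$ and $T\cdot M_1>0$.
\end{proof}

\begin{lemma}\label{lm:siu}
Suppose that $\G_\sigma$ has an invariant current of class $T$. Then $T$ is nef.
Moreover, either a positive multiple of $T$ is effective, or $\G_\sigma$ has a
diffuse invariant current of class $T$.
\end{lemma}

\begin{proof}
By Siu's theorem \cite{Siu} the current can be written as
$\Theta=\sum\nu_j[C_j]+R$. Here $\nu_j>0$, the $C_j$ are irreducible curves, and
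$R$ is a closed positive current with no mass on curves. The measure
$\Theta\wedge i\theta\wedge\bar\theta$ is zero and is a sum of non-negative terms,
so each term is zero. Thus the $C_j$ are invariant and, by the Cauchy--Schwarz
inequality, $R\wedge\theta=0$. By Lemma \ref{lm:iso} we have $T\cdot C_j=0$, and
hence $T\cdot[R]=T^2=0$.

Assume $R\ne0$. For each $\varepsilon>0$ the set where the Lelong number of $R$ is
at least $\varepsilon$ is finite. On a surface this implies that $[R]$ is nef
\cite{Dem}. So $[R]^2\ge0$, and by \eqref{hodge} $[R]$ is a positive multiple of
$T$. Then $T$ is nef, and a multiple of $R$ is the required diffuse current.

Assume $R=0$. A curve which is not one of the $C_j$ meets $\sum\nu_jC_j$
non-negatively, and $T\cdot C_j=0$. So $T$ is nef. If there are infinitely many
$C_j$, a multiple of $T$ is effective by Theorem \ref{th:lines}(iii). Otherwise
the system $\sum x_j[C_j]=T$, $x_j\ge0$, has rational coefficients and a real
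solution. It therefore has a rational solution, and again a multiple of $T$ is
effective.
\end{proof}

The properties of being nef and of being effective do not depend on $\sigma$, and
they hold over $\Qb$ if and only if they hold over $\C$.

\section{The Main Theorem}

\begin{definition}\label{df:exc}
A system \eqref{sys} with algebraic coefficients is exceptional if all three of the
following conditions hold:

(E1) it has a null class $T$;

(E2) no positive multiple of $T$ is effective;

(E3) for every embedding $\sigma$, the foliation $\G_\sigma$ has a diffuse
invariant current of class $T$.
\end{definition}

\begin{theorem}\label{th:main}
(i) There is an algorithm whose input is a system \eqref{sys} with algebraic
coefficients and which, if it stops, returns an integer $B$ such that every
irreducible invariant algebraic curve of the system has degree at most $B$.

(ii) The algorithm stops for every system which is not exceptional.

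(iii) A system which satisfies one of the conditions of Table 1 is not
exceptional.
\end{theorem}

\begin{center}
\begin{tabular}{|c|p{11.8cm}|}
\multicolumn{2}{r}{\bf Table 1}\\[1mm]
\hline
Case & Sufficient condition\\
\hline\hline
1 & For at least one embedding $\sigma$, the foliation $\G_\sigma$ has no diffuse
invariant current.\\
\hline
2 & $d\ge1$ and $\F$ has at least $d^2$ distinct non-dicritical singular points.\\
\hline
3 & The intersection matrix of some finite set of irreducible invariant curves of
$\G$ is not negative definite.\\
\hline
4 & The null class exists and $K_S\cdot T\le0$, where $K_S$ is the canonical class
of $S$.\\
\hline
\end{tabular}
\end{center}

\begin{observation}
The algorithm is not told which of (E1)--(E3) fails. For an exceptional system, if
there is one, we obtain Theorem \ref{th:lines}(iii) but no bound for the degree.
\end{observation}

\noindent{\it Proof of the Main Theorem.} We first compute $S$, $W$ and the sets
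$A(r)$, $r\in\mathcal R$. If $T$ exists, we then run two searches in parallel:

\smallskip
(a) for a certificate;

(b) for an integer $m>0$ and an effective divisor $D\sim mT$ whose components are
all orthogonal to $T$. For this we compute $H^0(S,mT)$ for $m=1,2,\dots$, and test
one member whenever this space is not zero.

\smallskip
Suppose that neither search ends. By Lemmas \ref{lm:dual} and \ref{lm:siu}, $T$ is
nef. If some $D\sim mT$ were effective, then $T\cdot D=0$ would force every
component of $D$ to be orthogonal to $T$, and (b) would end. So (E2) holds.
Lemmas \ref{lm:dual} and \ref{lm:siu}, applied to each $\sigma$, now give (E3).
Hence the system is exceptional.

To prove (i) and (ii) it remains to compute $B$ in three situations: there is no
null class, (a) ends, or (b) ends. We do this in \S\S\ref{ss:no}--\ref{ss:eff}.
Statement (iii) is proved in \S\S\ref{ss:pts}--\ref{ss:rest}.

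\subsection{Systems without a null class}\label{ss:no}

Each non-empty $A(r)$ is a single class $c_r$. We take for $B$ any non-negative
integer which is at least as large as all the numbers $H\cdot c_r$.

\subsection{Systems with a certificate}

Let $C$ be an irreducible invariant curve with class on the line $c+\Q T$. At the
smooth points of $C$, the tangent vectors of $\eta_1$-length one belong to
$\mathcal K_\sigma$. So \eqref{cert} gives $\int_C\alpha\ge\int_C\eta_1$, and by
Stokes' theorem $\Lambda\cdot C\ge M_1\cdot C$. Since $\Lambda\cdot T=0$, we obtain
$$H\cdot C\le M_1\cdot C\le\Lambda\cdot C=\Lambda\cdot c .$$
The maximum over the finitely many lines gives $B$.

\subsection{Systems with an effective multiple of the null class}\label{ss:eff}

Let $D\sim mT$ be the divisor found by (b). An irreducible invariant curve $C$
satisfies $C\cdot D=0$. So it is a component of $D$, in which case
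$H\cdot C\le H\cdot D$, or it is disjoint from $D$. We consider the second case.

We fix one of the lines of Theorem \ref{th:lines}. As $T$ is primitive, the
integral classes on this line, if there are any, form a computable progression
$c+\Z T$. Thus $C\sim c+tT$ with $t\in\Z$, and it suffices to bound $|t|$.

Blowing up points of $D$ does not affect $C$. After doing so, and pulling back
$c$, $T$ and $D$, we may assume that the support $\Gamma$ of $D$ has smooth
components $D_i$ and normal crossings. We still have $T\cdot D_i=0$. Since $C$
misses $\Gamma$,
\begin{equation}\label{triv}
c|_Y+t\,T|_Y=0\quad\text{in }\Pic(Y)
\end{equation}
for every effective divisor $Y$ supported on $\Gamma$. In particular we may assume
$c\cdot D_i=0$ for all $i$, since otherwise the line contains no such curve.

The classes $c|_{D_i}$ and $T|_{D_i}$ are algebraic points of the Jacobian of
$D_i$. We use the N\'eron--Tate height $\hat h$ of a symmetric projective embedding
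of the Jacobian. It is quadratic and vanishes exactly at the torsion points
\cite{HS}. The embedding and the group law can be constructed explicitly
\cite{And}. The Nullstellensatz, applied to the duplication formulas, gives a
computable bound for $|h(2P)-4h(P)|$, where $h$ is the naive height. So Tate's limit
yields $\hat h$ to any accuracy. By computing multiples of a point and
approximating its height in parallel, we find either its order or a positive lower
bound for its height.

\subsubsection{The case when some $T|_{D_i}$ has infinite order}

By \eqref{triv} we have $t^2\,\hat h(T|_{D_i})=\hat h(c|_{D_i})$. This bounds $|t|$.

\subsubsection{The case when all $T|_{D_i}$ have finite order and $T|_\Gamma$ does not}

Choose $a>0$ such that $aT$ is trivial on each $D_i$. By \eqref{triv} we may assume
that the same holds for $ac$. A line bundle on $\Gamma$ which is trivial on each
component is given by gluing constants at the nodes. It is thus a point of
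$(\Qb^*)^\beta$, where $\beta$ is the first Betti number of the dual graph of
$\Gamma$. Let $\tau$ and $\gamma$ be the points given by $aT$ and $ac$. We can
decide whether the coordinates of $\tau$ are roots of unity, and in the present case
some $\tau_j$ is not. Relation \eqref{triv} gives $\gamma_j\tau_j^{\,t}=1$. Hence
$|t|\,h(\tau_j)=h(\gamma_j)$, where $h$ is the Weil height, and $h(\tau_j)>0$ by
Kronecker's theorem. This bounds $|t|$.

\subsubsection{The case when $T|_\Gamma$ has finite order}

Choose a positive multiple $b$ of $m$ such that $bT$ is trivial on $\Gamma$, and put
$Y=(b/m)D\sim bT$. Let $\mathcal N$ be the nilradical of $\OO_Y$. The exponential,
which is a finite sum on $\mathcal N$, gives an exact sequence
$$0\longrightarrow\mathcal N\longrightarrow\OO_Y^*\longrightarrow\OO_\Gamma^*
\longrightarrow1 .$$
The global units on $\Gamma$ are locally constant, so they lift to $Y$. Hence the
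kernel of $\Pic(Y)\to\Pic(\Gamma)$ is the vector space $H^1(Y,\mathcal N)$. The
vector corresponding to a bundle in the kernel is computed by taking the logarithms
of transition functions which are equal to $1$ on $\Gamma$. Let $e$ be the vector
of $bT|_Y$.

\smallskip
\textbf{Subcase $e\ne0$.} If \eqref{triv} has a solution, then $bc|_Y$ also lies in
the kernel, and its vector $e'$ satisfies $e'+te=0$. This linear equation
determines $t$.

\smallskip
\textbf{Subcase $e=0$.} Then $\OO_Y(Y)\simeq\OO_Y$. We have $H^1(S,\OO_S)=0$, so
the sequence
$$0\longrightarrow\OO_S\longrightarrow\OO_S(Y)\longrightarrow\OO_Y(Y)
\longrightarrow0$$
gives a section of $\OO_S(Y)$ with no zero on $Y$. Together with the section which
defines $Y$, it gives a morphism $S\to\PP_1$ having $Y$ as a fibre. Since
$C\cdot Y=0$, the curve $C$ lies in a fibre. As $H$ is nef,
$H\cdot C\le H\cdot Y$.

\smallskip
This completes the proof of (i) and (ii).

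\subsection{Systems with at least $d^2$ non-dicritical singular points}\label{ss:pts}

We prove Case 2 of Table 1, in the following more precise form.

\begin{lemma}
Let $d\ge1$. If the null class exists, then $\F$ has at most $d^2$ non-dicritical
singular points. If it has exactly $d^2$, then a positive multiple of $T$ is
effective.
\end{lemma}

\begin{proof}
Let $X$ be a homogeneous vector field of degree $d$ on $\C^3$ which defines $\F$,
and let $\mathcal E$ be the Euler field. Then $X\wedge\mathcal E$ vanishes at
finitely many points of $\PP_2$. Choose a line $\ell=0$ which avoids $\Sing\F$, with
pull-back $L$. Represent $T/(T\cdot H)$ by $\Delta=L+\sum a_iE_i$, and let $\kappa$
be a cofactor of $\Delta$ with residue zero.

Evaluating $\kappa$ on the projection of $X$ gives a homogeneous rational function
$\kappa(X)$ of degree $d-1$. By Definition \ref{df:cof}, the function
$$K=X(\ell)/\ell-\kappa(X)$$
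is regular over $\PP_2\setminus\Sing\F$. It is therefore a homogeneous polynomial of
degree $d-1$. Put $X'=X-K\mathcal E$. On the affine plane $\ell=1$ we have
\begin{equation}\label{Xp}
X'=v+\kappa(v)\,\mathcal E ,
\end{equation}
where the vector field $v=X-X(\ell)\mathcal E$ is tangent to this plane and defines
$\F$ on it.

We claim that $X'$ vanishes at every non-dicritical singular point $z_0$. The curves
$E_i$ over $z_0$ are invariant, so $\Delta\cdot E_i=0$ for each of them. By negative
definiteness their coefficients $a_i$ vanish. Thus $\Delta$ is zero near
$\pi^{-1}(z_0)$. Choose a singular point $z$ of $\G$ over $z_0$. If $z_0$ was not
blown up, take $z=z_0$. Otherwise such a point exists by the Camacho--Sad formula
\cite{Bru}, since an $E_i$ over $z_0$ is invariant and has $E_i^2<0$.

All the blow-ups are centred at singular points, so $v$ lifts near $z$ to
$\varphi v_z$ with $\varphi$ regular. The residue being zero, $\kappa(v_z)\in I_z$.
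Hence the regular function $\kappa(v)$ vanishes at $z_0$. So does $v$, and the claim
follows from \eqref{Xp}.

The three components of $X'$ have no common factor, because
$X'\wedge\mathcal E=X\wedge\mathcal E$. So two general linear combinations
$F_1,F_2$ of them are coprime. By B\'ezout's theorem there are at most $d^2$
non-dicritical singular points.

Suppose that there are exactly $d^2$. Then $F_1=0$ and $F_2=0$ meet transversally
in these points and nowhere else. By Noether's theorem \cite{Fult}, each component
of $X'$ lies in the ideal $(F_1,F_2)$. Having degree $d$, it is a linear combination
of $F_1$ and $F_2$. Hence $X'(\ell_0)=0$ for some linear form $\ell_0\ne0$, that is,
$X(\ell_0)=K\ell_0$.

Put $u=\ell_0/\ell$. Then $X(u)/u=-\kappa(X)$, so by \eqref{gauge} the divisor
$\Delta'=\Delta+\dv u$ has the cofactor $0$. All its components are therefore
invariant. Write $\Delta'=\Delta_+-\Delta_-$, where $\Delta_\pm$ are effective and
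have no common component. The divisor $\Delta_-$ is supported on the $E_i$, and
Lemma \ref{lm:iso} gives
$$0=\Delta'\cdot\Delta_-=\Delta_+\cdot\Delta_--\Delta_-^2\ \ge\ -\Delta_-^2 .$$
By negative definiteness $\Delta_-=0$. Thus $\Delta'$ is effective.
\end{proof}

\subsection{The remaining systems of Table 1}\label{ss:rest}

In Case 1 the system is not exceptional by definition. In the other two cases we may
assume that $T$ exists, and we show that (E2) fails.

In Case 3 there are irreducible invariant curves $C_j$ and integers $z_j$, not all
zero, with $(\sum z_jC_j)^2\ge0$. Distinct curves meet non-negatively, so the
effective divisor $Z=\sum|z_j|C_j$ also satisfies $Z^2\ge0$. Since $Z\cdot T=0$, its
class is a positive multiple of $T$ by \eqref{hodge}.

In Case 4 we have $(K_S-T)\cdot H<0$, so $h^2(S,T)=h^0(S,K_S-T)=0$. The
Riemann--Roch theorem then gives $h^0(S,T)\ge1-\frac12K_S\cdot T\ge1$.

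This proves (iii) and completes the proof of Theorem \ref{th:main}. \hfill$\square$

\end{document}
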